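\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\eps}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\MIPco}{\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}}
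\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Positivity is $\Pi^0_2$-complete]{Positivity is $\Pi^0_2$-complete in tensor products of free algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mehta, Slofstra, and Zhao proved that positivity in the tensor square of a free $*$-algebra is coRE-hard, as is trace-positivity in a free $*$-algebra with enough generators. They conjectured that both problems are $\Pi^0_2$-complete. We prove both conjectures, with the smallest possible number of generators, for free algebras and for all free products of cyclic groups. It is also $\Pi^0_2$-complete to decide whether the commuting operator value of a nonlocal game is at most $1/2$, even with two answers and a fixed number of questions. The proof combines $\MIPco$ with a quantitative tracial version of Higman's embedding theorem. Assuming the polynomial-time oracularizable form of $\MIPco$, we further show that a convex body is the joint numerical range of rational elements of $C^*(\F_2\times\F_2)$ if and only if it is effectively closed.
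\end{abstract}

\maketitle

\section{Introduction}

A self-adjoint element $\alpha$ of a complex $*$-algebra $\mcA$ is \emph{positive} if every $*$-representation sends it to a positive operator. It is \emph{trace-positive} if $\tau(\alpha)\geq0$ for every tracial state $\tau$. When $\mcA$ is the complexification of a finitely presented $*$-algebra $\mcA_\Q$ over $\Q$, these notions give decision problems. Positivity in a free algebra is decidable, because positive elements are sums of squares of bounded degree \cite{Hel02,McC01}. Mehta, Slofstra, and Zhao \cite{MSZ23} showed that the situation changes for the problems
\begin{gather*}
\text{Given self-adjoint $\alpha\in\mcA_\Q\otimes\mcA_\Q$, is $\alpha$ positive in $\mcA\otimes\mcA$?}\tag{Pos}\\
\text{Given self-adjoint $\alpha\in\mcA_\Q$, is $\alpha$ trace-positive in $\mcA$?}\tag{TrPos}
\end{gather*}
For free algebras, free groups, and the groups $\Z_m^{*n}$, they proved that (Pos) is coRE-hard outside the trivial cases, and that (TrPos) is coRE-hard when the number of generators is large enough. They conjectured that both problems are $\Pi^0_2$-complete, and asked how many generators are needed for (TrPos).

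Lin has since proved that $\MIPco$ \cite{Lin25}, which adds RE-hardness when the number of generators is allowed to vary. Both hardness results lie on the first level of the arithmetical hierarchy, and leave open whether the problems can be solved with an oracle for the halting problem. In this paper we prove the two conjectures and determine the number of generators. Our results apply to the following algebras:
\begin{enumerate}[({A}1)]
\item the free $*$-algebra $\Q^*\ang{x_1,\dots,x_n}$ on $n\geq1$ variables and their adjoints;
\item the free algebra $\Q\ang{x_1,\dots,x_n}$ on $n\geq2$ self-adjoint variables;
\item the group algebra $\Q G$, where $G\neq\Z_2*\Z_2$ is a free product of finitely many, and at least two, nontrivial cyclic groups.
\end{enumerate}
Family (A3) contains the free groups $\F_n$ for $n\geq2$, and the groups $\Z_m^{*n}$ for $n\geq3$, $m\geq2$ or $n\geq2$, $m\geq3$.

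\begin{theorem}\label{thm:pos}
For every algebra in \textup{(A1)--(A3)}, the problem \textup{(Pos)} is $\Pi^0_2$-complete.
\end{theorem}

\begin{theorem}\label{thm:trpos}
For every algebra in \textup{(A1)--(A3)}, the problem \textup{(TrPos)} is $\Pi^0_2$-complete.
\end{theorem}

The list cannot be enlarged within these families. The omitted algebras are $\Q[x]$ with $x=x^*$, and the group algebras of cyclic groups and of $\Z_2*\Z_2$. For these, the irreducible representations of $\mcA$ and $\mcA\otimes\mcA$ have dimension at most $4$. Both problems can be checked on irreducible representations, and so are decidable by Tarski's theorem (compare the last example in \cite{MSZ23}).

Positivity in $\C\Z_2^{*n}\otimes\C\Z_2^{*n}$ governs the commuting operator value $\omega_{qc}$ of nonlocal games with two answers. Fanizza et al.\ \cite{FKM25} showed that deciding $\omega_{qc}(\mcG)\leq1/2$ is coRE-hard, and Lin's theorem shows that it is RE-hard. Lin's theorem also implies that no algorithm computes the norm of $C^*(\F_2\times\F_2)$ \cite{GS25}, which answers a question from \cite{FNT14}. We obtain the exact complexity of the first problem, and we show that the failure of computability already occurs for a single element.

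\begin{theorem}\label{thm:games}
There is an integer $n_0$ such that deciding $\omega_{qc}(\mcG)\leq1/2$ is $\Pi^0_2$-complete for games $\mcG$ with $n_0$ questions and two answers per player. Some such game has a noncomputable value. For every $G$ in \textup{(A3)}, some element of $\Q[G\times G]$ has noncomputable norm in the full group $C^*$-algebra.
\end{theorem}

It is then natural to ask exactly which values occur. A real number is \emph{right-c.e.}\ if it is the infimum of a computable sequence of rationals. A compact convex set in $\R^d$ is \emph{effectively closed} if it is the intersection of an RE family of closed rational half-spaces. The three theorems above use only the qualitative content of $\MIPco$. The next one uses the form of that theorem in which the verifier runs in polynomial time and the honest strategies are oracularizable. This form, stated as (O) in Section~\ref{ss:games}, says more than the equality of the two classes. We do not prove it here, so we carry it as an explicit hypothesis. No other theorem depends on it.

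\begin{theorem}\label{thm:universal}
Assume \textup{(O)}, and let $G$ be a group in \textup{(A3)}.
\begin{enumerate}[(a)]
\item For a compact convex set $K\subset\R^d$ with nonempty interior, the following are equivalent:
\begin{enumerate}[(i)]
\item $K$ is effectively closed;
\item $K=\{(\varphi(\alpha_1),\dots,\varphi(\alpha_d)):\varphi\text{ a state}\}$ for some self-adjoint $\alpha_1,\dots,\alpha_d\in\Q[G\times G]$;
\item $K=\{(\tau(\alpha_1),\dots,\tau(\alpha_d)):\tau\text{ a tracial state}\}$ for some self-adjoint $\alpha_1,\dots,\alpha_d\in\Q G$.
\end{enumerate}
\item The norms in $C^*(G\times G)$ of elements of $\Q[G\times G]$ are exactly the nonnegative right-c.e.\ reals.
\item For some $n_1$, the commuting operator values of games with $n_1$ questions and two answers per player are exactly the right-c.e.\ reals in $[0,1]$.
\end{enumerate}
\end{theorem}

Part (c) resembles the description of entropies of multidimensional shifts of finite type in \cite{HM10}. Other problems about games are known to lie on the second level of the hierarchy. Deciding whether the finite-dimensional value equals $1$ is $\Pi^0_2$-complete \cite{MNY22}, and the existence of a perfect strategy in a finite von Neumann algebra is $\Sigma^0_2$-complete \cite{DM26}. The first result concerns a different model. The second concerns exact solutions of relations, whereas a positivity statement has to control all approximate solutions too.

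For the proof, we need to place infinitely many of Lin's games inside one polynomial. We attach the games to the binary digits of a real number, so that cheating in a game attached to the $j$th digit gains only $2^{-j}$. We then present the whole infinite system by finitely many relations, losing a factor polynomial in $j$ at the $j$th digit. The idea of beating a polynomial isoperimetric function with a geometric series is from \cite{MSZ23}. Two further ingredients are needed here. The first is an embedding theorem which handles arbitrary Boolean constraints and extends every trace (Section~\ref{sec:finite}). The second is a way of reading off the real number with an error that is quadratic in the error in the relations, so that a sum of squares can absorb it (Section~\ref{sec:digits}). Section~\ref{sec:transfer} reduces the number of generators, and the last two sections prove the main theorems.

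\section{Notation and background}

\subsection{Algebras and states}

Representations are by bounded operators, and states are vector states of representations. An \emph{involution} is a self-adjoint unitary. We read the eigenvalue $-1$ of an involution $x$ as the bit $1$, and put $[x]=(1-x)/2$. We set $\sgn(0)=1$.

A tracial state $\tau$ on $\mcA$ determines a state $\varphi_\tau$ on $\mcA\otimes\mcA$ by
\[
\varphi_\tau(a\otimes b)=\tau(ab^*),\qquad a,b\in\mcA_\Q .
\]
Indeed, $a$ acts on the GNS space of $\tau$ by left multiplication, and $b$ by right multiplication by $b^*$. Let $\mathsf m:\mcA_\Q\otimes\mcA_\Q\to\mcA_\Q$ be the $\Q$-linear map with $\mathsf m(a\otimes b)=(ab^*+ba^*)/2$. Its values are self-adjoint, and $\tau(\mathsf m(\alpha))=\varphi_\tau(\alpha)$ for self-adjoint $\alpha$.

Let $x_1,\dots,x_n$ generate $\Z_2^{*n}$, and put $x_0=1$. A \emph{Bell functional} is an element $\beta=\sum_{i,j=0}^n\beta_{ij}\,x_i\otimes x_j$ with rational coefficients. We write $\norm{\beta}_1=\sum|\beta_{ij}|$.

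\begin{definition}\label{def:description}
Let $K\subset\R^d$ be nonempty, compact and convex. A \emph{description of $K$ over $\mcA_\Q$} consists of self-adjoint elements $\ell=(\ell_1,\dots,\ell_d)$ and $D$ of $\mcA_\Q\otimes\mcA_\Q$ such that
\begin{enumerate}[({D}1)]
\item $\dist(\varphi(\ell),K)\leq\varphi(D)$ for every state $\varphi$, and
\item for every $c\in K$ there is a tracial state $\tau$ on $\mcA$ with $\varphi_\tau(\ell)=c$ and $\varphi_\tau(D)=0$.
\end{enumerate}
\end{definition}

Distances in $\R^d$ are Euclidean. If $h_K(\theta)=\max_{c\in K}\theta\cdot c$ and $C\geq|\theta|$, then a description satisfies
\begin{equation}\label{eq:support}
\max_\varphi\varphi(\theta\cdot\ell-CD)=\max_\tau\varphi_\tau(\theta\cdot\ell-CD)=h_K(\theta).
\end{equation}

A \emph{tracial von Neumann algebra} comes with a faithful normal tracial state, and inclusions are assumed to preserve it. We write $L(H)$ for the von Neumann algebra of a group $H$, and $\lambda_g$ for its canonical unitaries.

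\begin{lemma}\label{lem:hnn}
Let $\mcM$ be a tracial von Neumann algebra, $\Delta\leq H$ countable groups, and $\psi:\Delta\to U(\mcM)$ a homomorphism. Some tracial von Neumann algebra containing $\mcM\,\bar\otimes\,L(H)$ has a unitary $s$ with $s(1\otimes\lambda_g)s^*=\psi(g)\otimes\lambda_g$ for all $g\in\Delta$.
\end{lemma}

\begin{proof}
Both $1\otimes\lambda_g$ and $\psi(g)\otimes\lambda_g$ have trace zero for $g\neq1$. Hence $1\otimes\lambda_g\mapsto\psi(g)\otimes\lambda_g$ extends to a trace-preserving isomorphism between von Neumann subalgebras. Every such isomorphism is implemented by a unitary in the corresponding HNN extension, which is tracial \cite{Ued05,FV12}.
\end{proof}

\subsection{Computability}

We use many-one reductions, and $\N=\{1,2,\dots\}$. A set is in $\Pi^0_2$ if it has the form $\{x:(x,y)\in\mcL\text{ for all }y\}$ with $\mcL$ in RE. The set of Turing machines that halt on every input is $\Pi^0_2$-complete. A \emph{polynomial-time family} is a polynomial-time function $w\mapsto A_w$ on binary strings. We write $\poly(k)$ for a quantity bounded by a polynomial in $k$ that depends only on the data fixed in the statement being proved.

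The upper bounds come from the usual moment relaxations \cite{NPA08}.

\begin{lemma}\label{lem:upper}
Let $\mcA_\Q$ be finitely presented. For self-adjoint $\alpha\in\mcA_\Q$, $R\in\N$ and $t\in\Q$, the following property is RE: $\varphi(\alpha)<t$ for all vector states $\varphi$ of representations in which the generators have norm at most $R$. The same holds for tracial states. In particular, positivity and trace-positivity are in $\Pi^0_2$.
\end{lemma}

\begin{proof}
For large $k$, consider the unital hermitian functionals $f$ on $*$-polynomials of degree at most $k$ such that
\[
f(\alpha)\geq t,\quad |f(u)|\leq R^{\deg u},\quad f(urv)=0,\quad f(a^*a)\geq0,\quad f(a^*(R^2-x^*x)a)\geq0 .
\]
Here $u,v$ range over monomials, $r$ over defining relations, $x$ over generators and $a$ over polynomials, as far as the degree permits. In the tracial case we add $f(uv)=f(vu)$. Tarski's theorem decides whether such an $f$ exists. By compactness and the GNS construction, one exists for all $k$ if and only if the property fails. Finally, $\alpha$ is positive, or trace-positive, if and only if the corresponding property holds for $(-\alpha,R,1/R)$ for all $R$.
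\end{proof}

\subsection{Nonlocal games}\label{ss:games}

A nonlocal game has finite question and answer sets, a rational distribution on pairs of questions, and a winning predicate. A commuting operator strategy consists of a unit vector and a POVM for each question of each player, with Alice's operators commuting with Bob's. The measurements can be taken to be projective (PVMs) without changing the answer probabilities \cite{Fri12}. The best winning probability is $\omega_{qc}$.

\begin{theorem}[Lin \cite{Lin25}]\label{thm:lin}
There is a computable map from Turing machines $M$ to games $\mcG_M$, with the same questions and answers for both players, such that:
\begin{enumerate}[(a)]
\item if $M$ halts, then $\omega_{qc}(\mcG_M)\leq1/2$;
\item if $M$ does not halt, then there are PVMs $(P^q_a)_a$ in a tracial von Neumann algebra with $P^q_aP^{q'}_{a'}=0$ whenever $(q,q')$ has positive probability and $(a,a')$ is a losing answer to it.
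\end{enumerate}
\end{theorem}

Part (b) says that $\mcG_M$ has a perfect synchronous strategy; see \cite{PSSTW16}, and \cite{AM25} for this formulation. We use games through the following interface.

\begin{definition}\label{def:test}
A \emph{test} for a set $\mcK$ of binary strings consists of a polynomial $p$ and a polynomial-time algorithm. Given a string $T$ and $\rho\in\{0,1\}^{p(|T|)}$, the algorithm outputs two questions $q,q'$ and a circuit $V_{T,\rho}$ which accepts or rejects pairs of answers in $\{0,1\}^{p(|T|)}$. We require:
\begin{enumerate}[({T}1)]
\item If $T\notin\mcK$, there are PVMs $(P^q_a)_a$ in a tracial von Neumann algebra such that, for every $\rho$, the PVMs $P^q$ and $P^{q'}$ commute, and $P^q_aP^{q'}_{a'}=0$ whenever $V_{T,\rho}$ rejects $(a,a')$.
\item If $T\in\mcK$, then every commuting operator strategy is rejected with probability at least $1/p(|T|)$ for at least one $\rho$.
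\end{enumerate}
\end{definition}

A strategy with the commutation property in (T1) is called \emph{oracularizable}. The hypothesis in Theorem~\ref{thm:universal} is
\begin{equation*}
\text{Every RE set has a test.}\tag{O}
\end{equation*}
This is implied by $\MIPco$ with a polynomial-time verifier and perfect oracularizable honest strategies. Such strategies are the ones used in the compression method of \cite{JNVWY20,Lin25}; compare also the application of Lin's theorem to constraint satisfaction problems in \cite{CDZ26}. For Theorems~\ref{thm:pos}--\ref{thm:games}, a padded version of (O) is enough, and we can deduce it from Theorem~\ref{thm:lin}.

\begin{lemma}\label{lem:padding}
Let $\mcL\subseteq\N\times\N$ be RE. There is a computable injection $N:\N\times\N\to2\N$ with $N(e,n)\geq2e+3$ such that:
\begin{enumerate}[(a)]
\item in time $\poly(j)$ we can decide whether $j=N(e,n)$ for some $(e,n)$, and find this pair;
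\item the set $\{1^{N(e,n)}:(e,n)\in\mcL\}\cup\{0^j:j\geq1\}$ has a test.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mcG$ be the game from Theorem~\ref{thm:lin} for a machine that halts if and only if $(e,n)\in\mcL$, and let $k$ be its number of answers. Add a question $(q,a)$ with a one-bit answer for every question $q$ and answer $a$, and consider two kinds of checks.
\begin{itemize}
\item One player gets $q$ and the other gets $(q,a)$. The bit must be $1$ exactly when the answer to $q$ is $a$. We include both assignments of the roles.
\item For $(q,q')$ of positive probability and a losing answer $(a,a')$, Alice gets $(q',a')$ and Bob gets $(q,a)$. They must not both answer $1$.
\end{itemize}
If $(e,n)\notin\mcL$, then answering $(q,a)$ with the projection $P^q_a$ gives PVMs as in (T1).

Suppose that $(e,n)\in\mcL$, and that a projective strategy with vector $\xi$ fails each check with probability at most $\eps\leq1$. Let $A^q_a,B^q_a$ be the players' projections for the original questions, and let $A^{(q,a)},B^{(q,a)}$ be their projections for the bit $1$. For every losing quadruple,
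\[
\norm{(A^q_a-B^{(q,a)})\xi}^2\leq\eps,\qquad\norm{(B^{q'}_{a'}-A^{(q',a')})\xi}^2\leq\eps,\qquad\ang{B^{(q,a)}\xi,A^{(q',a')}\xi}\leq\eps .
\]
Thus $\ang{A^q_a\xi,B^{q'}_{a'}\xi}\leq3\sqrt\eps$, and the strategy loses $\mcG$ with probability at most $3k^2\sqrt\eps$. It follows that $\eps\geq1/(36k^4)$.

Now run an algorithm that goes through all pairs $(e,n)$ in a fixed order. For each pair it writes down the checks, and then waits until the elapsed time is even and at least $\max(36k^4,2e+3)$. Let $N(e,n)$ be this time. Running the algorithm for $j$ steps gives (a). On input $1^{N(e,n)}$ the test uses $\rho$ to select a check, reading strings that encode no answer as some default answer. On inputs $0^j$ it always rejects, and on all other inputs it always accepts.
\end{proof}

\subsection{Group theory}

The \emph{area} of a trivial word in a finite presentation is the least number of conjugates of relators and their inverses whose product is that word. If a word of length $n$ has area $k$, then the conjugating elements can be chosen of length $O(n+k)$ \cite{Ger93}. As in \cite{MSZ23}, we use the following embedding theorem.

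\begin{theorem}[Birget, Ol'shanskii, Rips, and Sapir \cite{BORS02}]\label{thm:bors}
A finitely generated group with word problem in \textup{NP} embeds in a finitely presented group in which trivial words of length $n$ have area $\poly(n)$.
\end{theorem}

\section{Approximate representations}\label{sec:approx}

Fix a von Neumann algebra $\fA$ on a Hilbert space and a unit vector $\xi$. Write $\varphi(a)=\ang{\xi,a\xi}$ and $\norm a_\xi=\norm{a\xi}$. For a unitary $u\in\fA$, put
\[
\sigma(u)=\inf\{\norm{u-v}_\xi:v\text{ a unitary in the commutant }\fA'\}.
\]
This plays the role of the synchronicity condition in \cite{MSZ23}. Parts (c) and (e) of the next lemma are the estimates with quadratic error.

\begin{lemma}\label{lem:basic}
Let $u,w\in\fA$ be unitaries, $x,y\in\fA$ involutions, and $a\in\fA$.
\begin{enumerate}[(a)]
\item $\sigma(u^*)=\sigma(u)$, $\sigma(uw)\leq\sigma(u)+\sigma(w)$, and $\sigma(u)\leq\sigma(w)+\norm{u-w}_\xi$.
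\item $\norm{uaw}_\xi\leq\norm a_\xi+\norm a\sigma(w)$.
\item If $a=a^*$, then $|\varphi(uau^*)-\varphi(a)|\leq2\sigma(u)\norm a_\xi+\norm a\sigma(u)^2$.
\item There is an involution $\bar x\in\fA'$ with $\norm{x-\bar x}_\xi=\sigma(x)$.
\item $|\varphi(x)-\varphi(y)|\leq(\sigma(x)+\norm{x-y}_\xi)^2$.
\item $\norm{u-\sgn(u+u^*)}_\xi\leq\norm{u^2-1}_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For unitaries $v,v'\in\fA'$ we have $u^*-v^*=u^*v^*(v-u)$, $uw-v'v=u(w-v')+v'(u-v)$, and $aw=a(w-v)+va$. These give (a) and (b). For (c), the vector $\eta=vu^*\xi-\xi$ has norm $\norm{u-v}_\xi$, and $\varphi(uau^*)=\ang{\xi+\eta,a(\xi+\eta)}$.

For (d), note that $\norm{x-v}_\xi^2=2-2\operatorname{Re}\varphi(xv)$. The functional $b\mapsto\varphi(xb)$ on $\fA'$ is normal and hermitian, so by the Jordan decomposition it attains its norm at an involution. Commuting involutions satisfy $\pm(y-\bar x)\leq(y-\bar x)^2/2$. Applying this to both $y$ and $x$ gives (e). Part (f) is functional calculus: for $|z|=1$, the larger of $|z-1|$ and $|z+1|$ is at least $1$.
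\end{proof}

We fix one choice of $\bar x$ for each $x$, and call it the \emph{mirror} of $x$. A group relation $u=w$ stands for the word $w^{-1}u$, so its error is $\norm{w^{-1}u-1}_\xi=\norm{u-w}_\xi$. Errors of products of unitaries are subadditive, because $uw-1=u(w-1)+(u-1)$.

\begin{lemma}\label{lem:ideal}
Suppose $f\in\C\F_k$ lies in the two-sided ideal generated by $r_1,\dots,r_m$. There is a constant $C$, independent of $\fA$ and $\xi$, such that all unitaries $u_1,\dots,u_k\in\fA$ satisfy
\[
\norm{f(u)}_\xi\leq C\Big(\sum_i\norm{r_i(u)}_\xi+\sum_j\sigma(u_j)\Big).
\]
\end{lemma}

\begin{proof}
Write $f$ as a linear combination of elements $gr_ih$ with $g,h\in\F_k$, and apply Lemma~\ref{lem:basic}(a) and (b).
\end{proof}

To \emph{measure} a list $\mathbf x=(x_1,\dots,x_m)$ of involutions is to measure its entries one after another. The outcome $a\in\{\pm1\}^m$ has probability
\[
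\mu_{\mathbf x}(a)=\norm{M_a\xi}^2,\qquad M_a=\frac{1+a_mx_m}2\cdots\frac{1+a_1x_1}2 .
\]
The operators $M_a^*M_a$ form a POVM, and later measurements do not affect the law of earlier outcomes. A list in $\fA$ and a list in $\fA'$ can be measured together. We call a list in $\fA$ \emph{$\eta$-commuting} if $\sigma(x_i)\leq\eta$ and $\norm{x_ix_j-x_jx_i}_\xi\leq\eta$ for all $i,j$. Repeated entries are allowed.

\begin{lemma}\label{lem:measure}
Let $\mathbf x$ be an $\eta$-commuting list of length $m$. Let $\mathbf y$ be a list of some of its entries, in any order, and let $\bar{\mathbf y}$ be the list of their mirrors. The following hold up to $O(m^5\eta^2)$ in total variation.
\begin{enumerate}[(a)]
\item The marginal of $\mu_{\mathbf x}$ on the entries of $\mathbf y$ is $\mu_{\mathbf y}$.
\item If $\mathbf x$ is the concatenation of $\mathbf x'$ and $\mathbf y$, then measuring $\mathbf x'$ and $\bar{\mathbf y}$ together gives the law $\mu_{\mathbf x}$.
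\end{enumerate}
\end{lemma}

\begin{proof}
Measure $\mathbf x$ and $\bar{\mathbf y}$ together. We claim that, except with probability $O(m^5\eta^2)$, every entry $x$ of $\mathbf y$ has the same outcome as $\bar x$. This gives (b) directly. Applying the claim to $\mathbf x$, and then to $\mathbf y$ in place of $\mathbf x$, shows that both laws in (a) are close to $\mu_{\bar{\mathbf y}}$.

For an involution $z$ and any operator $b$,
\[
\tfrac{1+z}2\,b\,\tfrac{1+z}2+\tfrac{1-z}2\,b\,\tfrac{1-z}2=\tfrac12(b+zbz).
\]
So the probability that $x$ and $\bar x$ disagree is an average of terms $\frac14\norm{(x-\bar x)ww'\xi}^2$. Here $w$ is a product of at most $m$ entries of $\mathbf x$, and $w'$ is a product of at most $m$ mirrors. Replacing the mirrors one at a time shows that $ww'\xi$ is within $m\eta$ of $u\xi$, for a product $u$ of at most $2m$ entries of $\mathbf x$. Now
\[
(x-\bar x)u\xi=(xu-ux)\xi+u(x-\bar x)\xi .
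\]
Moving $x$ through $u$ one letter at a time and using Lemma~\ref{lem:basic}(b) gives $\norm{xu-ux}_\xi=O(m^2\eta)$. Each disagreement therefore has probability $O(m^4\eta^2)$, and the claim follows from a union bound.
\end{proof}

\section{Finite presentations with polynomial loss}\label{sec:finite}

\begin{definition}
A \emph{system} consists of the following data.
\begin{itemize}
\item Variables $x_v$ indexed by binary strings. A polynomial-time decidable set of them are called \emph{Boolean}.
\item A polynomial-time family $(r_w)$ of group words in the variables.
\item A polynomial-time family $(C_w)$ of \emph{constraints}. Each is a list of Boolean variables, with a circuit saying which assignments of bits are allowed.
\item A finite set $\mcX_0$ of Boolean variables, and a finite set $\Lambda_0$ of \emph{affine relations} in $\mcX_0$, meaning rational linear combinations of $1$ and these variables.
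\end{itemize}
A \emph{model} assigns to the variables unitaries in a tracial von Neumann algebra, and to the Boolean variables involutions. We require that all $r_w$ equal $1$, that the affine relations vanish, and that the variables of each constraint commute and have joint spectrum in the allowed set.
\end{definition}

\begin{theorem}\label{thm:finite}
For every system there are a finite set $\mcX\supseteq\mcX_0$ and a finite set $\Lambda$ of affine relations in $\mcX$ with the following properties.
\begin{enumerate}[(a)]
\item The restriction of any model to $\mcX_0$ extends, in a larger tracial von Neumann algebra, to involutions indexed by $\mcX$ that satisfy $\Lambda$.
\item Suppose involutions in $\fA$ indexed by $\mcX$ satisfy $\sigma(x)\leq\delta$ for $x\in\mcX$ and $\norm\lambda_\xi\leq\delta$ for $\lambda\in\Lambda$. Then their restriction to $\mcX_0$ extends to unitaries $x_v\in\fA$, which are involutions for Boolean variables, such that
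\[
\sigma(x_v)\leq\poly(|v|)\delta,\qquad\norm{r_w-1}_\xi\leq\poly(|w|)\delta,\qquad\norm\lambda_\xi=O(\delta)\quad(\lambda\in\Lambda_0).
\]
Moreover, the list of $C_w$ is $\poly(|w|)\delta$-commuting, and measuring it gives a forbidden assignment with probability at most $\poly(|w|)\delta^2$.
\end{enumerate}
\end{theorem}

The bounds in (b) depend only on the system, and $\delta$ need not be small. We prove the theorem in three stages. We first replace the constraints by group relations, then make the presentation finite, and then make it affine.

\subsection{Removing the constraints}

For commuting involutions $a,b$, the involution $a\wedge b=(1+a+b-ab)/2$ is the AND of the two bits. It is multiplicative in each argument. So for commuting involutions $a,b,z_1,z_2$,
\begin{equation}\label{eq:beaver}
a\wedge b=\prod_{i,j\in\{0,1\}}(a^iz_1)\wedge(b^jz_2).
\end{equation}
This masking of the inputs is modelled on circuit randomization \cite{Bea91}. It lets us write every gate in terms of conjugates of a single AND gate.

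Add Boolean variables $J,z_1,z_2,z_3,z_4$ to $\mcX_0$, with the relations
\[
J=-1,\qquad z_4=z_1z_2,\qquad 2z_3=1+z_1+z_2-z_4 .
\]
Write the circuit of $C_w$ with NAND gates, with $J$ available as a constant input, and add a Boolean variable for each gate. Impose group relations saying that the inputs, the gates, $J$, $z_1$ and $z_2$ all commute, and that the output equals $J$. For each gate $g$ with inputs $a,b$, add four variables $t_{ij}$ and the group relations
\begin{equation}\label{eq:gate}
t_{ij}z_1t_{ij}^{-1}=a^iz_1,\qquad t_{ij}z_2t_{ij}^{-1}=b^jz_2,\qquad g=J\prod_{i,j}t_{ij}z_3t_{ij}^{-1}.
\end{equation}
Then delete the constraints. The new group relations form a polynomial-time family, indexed by $w$ and a counter.

Every model extends to the new system. Tensor with two qubits, and let $z_1,z_2$ be their Pauli $Z$ operators and $X_1,X_2$ their Pauli $X$ operators. Put
\[
t_{ij}=(1-[a]+[a]X_1)^i\,(1-[b]+[b]X_2)^j .
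\]
Then \eqref{eq:gate} holds by \eqref{eq:beaver}.

Conversely, suppose the estimates in Theorem~\ref{thm:finite}(b) hold for the new system. The inputs of $C_w$, followed by its gates and $J$, form a $\poly(|w|)\delta$-commuting list. By \eqref{eq:beaver}, the relations involving one gate imply algebraically that $a$ and $b$ commute and that $g=-(a\wedge b)$. So if an outcome for the list $(a,b,g)$ violates the NAND rule, then the corresponding product of three projections lies in the ideal generated by these relations. Up to renaming variables this is the same ideal for all gates. By Lemma~\ref{lem:ideal}, the outcome has probability at most $\poly(|w|)\delta^2$. The same bound applies to the outcome $0$ for $J$ or for the output. By Lemma~\ref{lem:measure}(a) and a union bound, measuring the whole list produces a correct accepting computation, except with probability $\poly(|w|)\delta^2$. This is the required estimate for $C_w$.

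\subsection{Group stage of the construction}

The next proposition uses Higman's rope trick \cite{Hig61}. The point is that the trick extends traces, by Lemma~\ref{lem:hnn}, and that Theorem~\ref{thm:bors} is applied only to an auxiliary group. Nothing is assumed about the word problem of the group defined by the $r_w$.

\begin{proposition}\label{prop:higman}
Let $(r_w)$ be a polynomial-time family of words in the free group $\F$ on the variables $x_v$. There are a finite set $\mcX_1$, a finite set $R_1\subset\Z_2^{*\mcX_1}$, and a homomorphism $\iota:\F\to\Z_2^{*\mcX_1}$ such that:
\begin{enumerate}[(a)]
\item $\iota(x_v)$ has length $\poly(|v|)$;
\item $\iota(r_w)$ is a product of $\poly(|w|)$ conjugates of elements of $R_1^{\pm1}$ by elements of length $\poly(|w|)$;
\item if $\mcM$ is a tracial von Neumann algebra and $\pi:\F\to U(\mcM)$ kills every $r_w$, then $\pi=\tilde\pi\circ\iota$ for a homomorphism $\tilde\pi$ from $\Z_2^{*\mcX_1}$ to the unitary group of a larger tracial von Neumann algebra, with $\tilde\pi(R_1)=\{1\}$.
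\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Finitely many generators.} Let $E_0$ be the free group on $a_0,a_1,c,t$. For a string $v$, let $a_v$ be the word in $a_0,a_1$ that spells $v$, and let $f_v=a_vca_v^{-1}$. The $f_v$ freely generate a subgroup of $\ang{a_0,a_1,c}$. Define $\iota_0:\F\to E_0$ by $\iota_0(x_v)=tf_vt^{-1}f_v^{-1}$. Given $\pi$, apply Lemma~\ref{lem:hnn} to this subgroup and $\psi(f_v)=\pi(x_v)$, and send $t$ to the resulting unitary. We get a homomorphism $\pi_0:E_0\to U(\mcM_0)$, with $\mcM_0\supseteq\mcM$ tracial, such that $\pi_0\circ\iota_0=\pi$.

\emph{An auxiliary group.} Let $E$ be the free product of $E_0$ and the free group on $d_0,d_1,z$. Let $d_w$ spell $w$ in $d_0,d_1$, and let $L\leq E$ be the subgroup generated by the elements
\[
l_w=d_wz\,\iota_0(r_w)\,z^{-1}d_w^{-1}.
\]
The elements of $L$ are the products
\[
d_{w_1}z\,g_1\,z^{-1}(d_{w_1}^{-1}d_{w_2})z\,g_2\,z^{-1}\cdots z\,g_k\,z^{-1}d_{w_k}^{-1},
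\]
where $k\geq0$, $w_i\neq w_{i+1}$, and $g_i\neq1$ is a power of $\iota_0(r_{w_i})$. No letter $z^{\pm1}$ cancels in such a product. Hence the $w_i$ and $g_i$ can be read off from the reduced word, and their lengths are at most its length. The exponent in $g_i$ is at most $|g_i|$ in absolute value. So membership in $L$ is decidable in polynomial time.

Let $\Delta=E*_LE'$ be the double of $E$ along $L$, where primes denote the second copy. Its word problem is solvable in polynomial time, as follows. Split a word into freely reduced syllables from $E$ and $E'$. While there are several syllables and one lies in the amalgamated subgroup, move it to the other copy and merge it with its neighbours. This reduces the number of syllables and does not increase the length. By the normal form theorem, the word is trivial if and only if the process ends with the empty word. Theorem~\ref{thm:bors} now embeds $\Delta$ in a finitely presented group $H=\ang{Y:R}$ with polynomially bounded area. We may assume that $Y$ contains the generators of $E$ and $E'$.

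\emph{Finitely many relations.} Take a third copy $\hat E$ of $E$ and a letter $s$. Consider the presentation with generators $Y$, $s$, and the generators of $\hat E$, and with relations $R$ and
\[
\hat ey=y\hat e,\qquad ses^{-1}=\hat ee,\qquad se's^{-1}=e',
\]
for $y\in Y$ and generators $e$ of $E$. For $l=l_w$, each equality in
\[
\hat l\,l=sls^{-1}=sl's^{-1}=l'=l
\]
has area $\poly(|w|)$. So $\hat l_w$, and hence the copy of $\iota_0(r_w)$ in $\hat E$, has area $\poly(|w|)$.

Extend $\pi_0$ to $E$ by sending $d_0,d_1,z$ to $1$. Then $\pi_0$ kills $L$, so there is a homomorphism $\psi:\Delta\to U(\mcM_0)$ which equals $\pi_0$ on $E$ and is trivial on $E'$. Send $y\mapsto1\otimes\lambda_y$ and $\hat e\mapsto\pi_0(e)\otimes1$, and take $s$ from Lemma~\ref{lem:hnn}. All the relations hold.

\emph{Involutions.} Replace each generator of the presentation by a product of four new involutions. Let $\mcX_1$ be the set of these involutions and $R_1$ the set of rewritten relators. Let $\iota(x_v)$ be the rewritten copy of $\iota_0(x_v)$ in $\hat E$. Then (a) and (b) hold. For (c), it remains to write a given unitary $u$ as a product of four involutions in a larger tracial algebra. Apply Lemma~\ref{lem:hnn} to $\ang{s_1s_2}\leq\Z_2*\Z_2=\ang{s_1,s_2}$ with $\psi(s_1s_2)=u$. The resulting unitary $\tilde s$ satisfies $u=(\tilde s\lambda_{s_1}\tilde s^*)(\tilde s\lambda_{s_2}\tilde s^*)\lambda_{s_2}\lambda_{s_1}$.
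\end{proof}

\subsection{Affine relations}

Say that a polynomial relation among involutions can be \emph{linearized} if there are finitely many extra involution variables and finitely many affine relations with two properties. First, the given relation lies in the two-sided ideal generated by the affine relations, in the group algebra of the free product of all the involutions. Second, every solution of the given relation in an algebra $\mcM$ extends to a solution of the affine relations in a matrix algebra over $\mcM$. Similar gadgets for Boolean constraints appear in \cite{Slo19,FKM25}.

\begin{lemma}\label{lem:linear}
Every relation $x_1x_2\cdots x_k=1$ among involutions can be linearized.
\end{lemma}

\begin{proof}
We build up to it in four steps. All variables below are involutions.

(1) \emph{The relation $ab=-ba$.} Add $c$ with $5c=3a+4b$. Then $c^2=1$ is equivalent to $ab+ba=0$.

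(2) \emph{The relations $ab=ba=c$.} Add four variables $d_{\eps\eta}$, for $\eps,\eta=\pm1$, with
\[
[d_{\eps\eta}]=(1+\eps a+\eta b+\eps\eta c)/4 .
\]
If $ab=ba=c$, the right sides are projections. Conversely, in the quotient algebra the four elements are idempotents, and the sum of any two is one of the idempotents $(1\pm a)/2$, $(1\pm b)/2$, $(1\pm c)/2$. If $p$, $q$ and $p+q$ are idempotents, then $pq+qp=0$. Multiplying by $p$ on either side gives $pq=qp=0$. So the four idempotents are orthogonal, and $ab=ba=c$. In particular, we can impose commutation and introduce products of commuting variables.

(3) \emph{The relation $c=aba$.} Add anticommuting $X,Z$ which commute with $a,b,c$. They generate a copy of $M_2(\C)$, in which we take them to be the Pauli matrices. Add variables for the products $aX$, $bZ$, $cZ$, and for
\[
B=(b+c+bZ-cZ)/2=\diag(b,c).
\]
Require $B$ to commute with $aX$. Multiplying the $2\times2$ matrices shows that this is equivalent to $ab=ca$.

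(4) \emph{The relation $x_1\cdots x_k=1$.} Add anticommuting $X,Z$ which commute with all the $x_j$. Add variables for $x_jZ$ and for
\[
\tilde x_j=(1+x_j+Z-x_jZ)/2=\diag(1,x_j).
\]
Using (3), add $b_1,\dots,b_{k-1}$ with $b_{j-1}=\tilde x_jb_j\tilde x_j$ for $1\leq j\leq k$, where $b_0=b_k=X$. These relations say that $\diag(1,x_1\cdots x_k)$ commutes with $X$, which means that $x_1\cdots x_k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By the first stage we may assume that there are no constraints. Add the group relations $x_v^2=1$ for all Boolean variables, and apply Proposition~\ref{prop:higman}. On the involutions $\mcX_0\sqcup\mcX_1$, consider the relations $\Lambda_0$, the relators $R_1$, and the relations $x_v=\iota(x_v)$ for $x_v\in\mcX_0$. Linearize the group relations among these by Lemma~\ref{lem:linear}, and let $\mcX$ and $\Lambda\supseteq\Lambda_0$ be the result. Part (a) follows from Proposition~\ref{prop:higman}(c).

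In the setting of (b), Lemma~\ref{lem:ideal} shows that the finitely many group relations hold with error $O(\delta)$. Put $u_v=\iota(x_v)\in\fA$. By Proposition~\ref{prop:higman} and Lemma~\ref{lem:basic}(a) and (b),
\[
\sigma(u_v)\leq\poly(|v|)\delta,\qquad\norm{r_w(u)-1}_\xi\leq\poly(|w|)\delta .
\]
Keep the given involutions for $x_v\in\mcX_0$. Put $x_v=\sgn(u_v+u_v^*)$ for the other Boolean variables, and $x_v=u_v$ for the rest. By Lemma~\ref{lem:basic}(f), $\norm{x_v-u_v}_\xi\leq\poly(|v|)\delta$. Replacing $u_v$ by $x_v$ one letter at a time, with Lemma~\ref{lem:basic}(a) and (b), gives the required estimates.
\end{proof}

\section{Reading binary digits with a Bell functional}\label{sec:digits}

Fix $d\geq1$. An \emph{array} is a family of bits $b=(b_{ij})$ with $1\leq i\leq d$ and $j\geq1$. It determines the point $c(b)\in[0,1]^d$ with coordinates $c_i(b)=\sum_j2^{-j}b_{ij}$. The following is our main technical result.

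\begin{theorem}\label{thm:digits}
Let $\mcK$ be a set with a test. Let $(F_T)$ be a polynomial-time family of circuits, where $F_T$ takes the bits $b_{ij}$ with $j\leq|T|$ as input. There are an integer $n$ and Bell functionals $\ell_1,\dots,\ell_d,D\in\Q\Z_2^{*n}\otimes\Q\Z_2^{*n}$ such that:
\begin{enumerate}[(a)]
\item If $F_T(b)=0$ for all $T\in\mcK$, then there is a tracial state $\tau$ with $\varphi_\tau(\ell)=c(b)$ and $\varphi_\tau(D)=0$.
\item For every state $\varphi$ there is a probability measure $\mu$ on arrays with
\[
\Big|\varphi(\ell)-\int c\,d\mu\Big|\leq\varphi(D),\qquad\mu(F_T=1)\leq\poly(|T|)\,\varphi(D)\quad(T\in\mcK).
\]
\end{enumerate}
\end{theorem}

\subsection{The system}

Let $Y$ be uniformly distributed in $[0,1]$, and let $Y'=Y+c\bmod1$. The carry $k$ in this addition equals $1$ with probability $c$. So $k$ has the right trace, but its expectation in an almost tracial state is correct only to first order. We use $k+Y'-Y$ in its place. This operator is the scalar $c$, and it is built from variables whose errors we can control to second order.

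The system has variables $g_0,\dots,g_d$ and the following Boolean variables:
\begin{itemize}
\item $e,e'$, and $e_i,e_i'$ for $0\leq i\leq d$;
\item $y_j$, $y_{ij}$, $b_{ij}$ and $k_{i,j-1}$ for $1\leq i\leq d$ and $j\geq1$, with $j$ written in unary;
\item a flag $p_T$ for every string $T$, and a list $\mathbf a_{T,q}$ of $p(|T|)$ answer bits for every $T$ and every question $q$, where $p$ is the polynomial of the test.
\end{itemize}
Put $Y=(2+e+e')/4$ and $Y_i=(2+e_i+e_i')/4$. The group relations are
\[
e_i=g_ieg_i^{-1},\qquad e_i'=g_ie'g_i^{-1},\qquad y_j=g_0^{j-1}y_1g_0^{1-j},\qquad y_{ij}=g_iy_jg_i^{-1}.
\]
The set $\mcX_0$ consists of $e,e',e_i,e_i',y_1$ and the $k_{i0}$. The only affine relation is $2Y=[y_1]+Y_0$. The constraints are:
\begin{enumerate}[({C}1)]
\item $[y_{ij}]+2[k_{i,j-1}]=[y_j]+[b_{ij}]+[k_{ij}]$.
\item $[p_T]=F_T(b)$. The list consists of the $b_{ij}$ with $j\leq|T|$, ordered by $j$ and then by $i$, followed by $p_T$.
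\item If $[p_T]=1$, then $V_{T,\rho}$ accepts $(\mathbf a_{T,q},\mathbf a_{T,q'})$. There is one such constraint for each $T$ and $\rho$, with $q,q'$ the corresponding questions. The list is $(p_T,\mathbf a_{T,q},\mathbf a_{T,q'})$.
\end{enumerate}
Let $\mcX$ and $\Lambda$ come from Theorem~\ref{thm:finite}, and let $n=|\mcX|$. Write $\lambda_x$ for the coefficient of $x\in\mcX$ in $\lambda\in\Lambda$. Define
\begin{align*}
\ell_i&=([k_{i0}]+Y_i-Y)\otimes1,\\
D_0&=2\sum_{\lambda\in\Lambda}\lambda\otimes\lambda+\Big(1+\sum_{\lambda,x}\lambda_x^2\Big)\sum_{x\in\mcX}(2-2\,x\otimes x).
\end{align*}
These are Bell functionals. We will take $D$ to be a large integer multiple of $D_0$.

\subsection{Proof of Theorem~\ref{thm:digits}(a)}

Let $b$ be as in (a), and let $c=c(b)$. Give $\Omega=\{0,1\}^{\Z}$ the uniform measure, and put $Y=\sum_{j\geq1}2^{-j}\omega_j$ and $[y_j]=\omega_j$. Consider three kinds of measure-preserving maps of $\Omega$: the shift; the map that flips every bit; and, for each $i$, the map that replaces $(\omega_j)_{j\geq1}$ by the digits of $Y+c_i\bmod1$. We work in the crossed product of $L^\infty(\Omega)$ by the group that they generate. It contains unitaries $g_0,\dots,g_d$ and an involution $u$ with
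\[
g_0y_jg_0^*=y_{j+1},\qquad uYu=1-Y,\qquad g_iYg_i^*=Y+c_i\bmod1\quad(i\geq1).
\]
The element $h=2Y-1$ anticommutes with $u$. Hence $e=h+\sqrt{1-h^2}\,u$ and $e'=h-\sqrt{1-h^2}\,u$ are involutions, and $(2+e+e')/4=Y$. Define $e_i,e_i',y_{ij}$ by the group relations. The affine relation then holds.

Let the variables $b_{ij}$ be the scalars given by the array, and let the $k_{ij}$ be the carries
\[
[k_{ij}]=\Big\lfloor\sum_{m\geq1}2^{-m}(\omega_{j+m}+b_{i,j+m})\Big\rfloor .
\]
These lie in $\{0,1\}$ almost everywhere, and (C1) is the rule for binary addition. Also $[k_{i0}]+Y_i-Y=c_i$.

Let $p_T$ be the scalar with $[p_T]=F_T(b)$. If $F_T(b)=0$, give the answer bits for $T$ any scalar values. If $F_T(b)=1$, then $T\notin\mcK$, and we use the bits of the PVMs from (T1), placed in a separate tensor factor. This is a model. Theorem~\ref{thm:finite}(a) turns it into a tracial state $\tau$ on $\C\Z_2^{*n}$ with $\varphi_\tau(\ell)=c$ and $\varphi_\tau(\lambda\otimes\lambda)=\tau(\lambda^2)=0$. Since $\varphi_\tau(x\otimes x)=1$, we get $\varphi_\tau(D_0)=0$. \qed

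\subsection{Proof of Theorem~\ref{thm:digits}(b)}

Let $\xi$ be the GNS vector of $\varphi$, and let $\fA$ be the von Neumann algebra generated by the first tensor factor. We have $(x\otimes1-1\otimes x)^2=2-2\,x\otimes x$ and
\[
\lambda^2\otimes1+1\otimes\lambda^2=2\,\lambda\otimes\lambda+(\lambda\otimes1-1\otimes\lambda)^2 .
\]
The Cauchy--Schwarz inequality therefore gives
\[
\delta^2:=\varphi(D_0)\geq\sum_{\lambda\in\Lambda}\norm{\lambda\otimes1}_\xi^2+\sum_{x\in\mcX}\norm{x\otimes1-1\otimes x}_\xi^2 .
\]
So Theorem~\ref{thm:finite}(b) applies, and we regard all variables of the system as elements of $\fA$.

\emph{The value of $\ell_i$.} Put $Y^{(j)}=g_0^jYg_0^{-j}$. Conjugating the affine relation by $g_0^{j-1}$ and using Lemma~\ref{lem:basic}(b), we get
\[
\norm{2Y^{(j-1)}-[y_j]-Y^{(j)}}_\xi\leq\poly(j)\delta .
\]
Multiply by $2^{-j}$ and sum over $j$. The sum telescopes, so $Z=Y-\sum_j2^{-j}[y_j]$ satisfies $\norm Z_\xi=O(\delta)$. Also $\norm Z\leq1$. By Lemma~\ref{lem:basic}(c),
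\[
\varphi(g_iZg_i^*)-\varphi(Z)=O(\delta^2).
\]
By Lemma~\ref{lem:basic}(e), $\varphi(Y_i)$ is within $O(\delta^2)$ of $\varphi(g_iYg_i^*)$, and $\varphi([y_{ij}])$ is within $\poly(j)\delta^2$ of $\varphi(g_i[y_j]g_i^*)$. Combining these estimates gives
\begin{equation}\label{eq:difference}
\varphi(Y_i-Y)=\sum_j2^{-j}\varphi([y_{ij}]-[y_j])+O(\delta^2).
\end{equation}

Measuring the five variables of (C1) violates the constraint with probability at most $\poly(j)\delta^2$. By Lemma~\ref{lem:measure}(a), the expected outcome of each of them is within $\poly(j)\delta^2$ of its expectation under $\varphi$. Hence
\[
\big|\varphi\big([y_{ij}]-[y_j]+2[k_{i,j-1}]-[k_{ij}]-[b_{ij}]\big)\big|\leq\poly(j)\delta^2 .
\]
Multiply by $2^{-j}$ and sum over $j$. The carries telescope to $[k_{i0}]$, so \eqref{eq:difference} gives
\begin{equation}\label{eq:value}
\varphi(\ell_i)=\sum_j2^{-j}\varphi([b_{ij}])+O(\delta^2).
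\end{equation}

\emph{The measure.} Measure all the $b_{ij}$ in the order used in (C2). The laws of the initial segments are consistent, so they define a probability measure $\mu$ on arrays. The first $j$ columns form a $\poly(j)\delta$-commuting list, by (C2). Lemma~\ref{lem:measure}(a) shows that $\mu(b_{ij}=1)$ is within $\poly(j)\delta^2$ of $\varphi([b_{ij}])$. By \eqref{eq:value}, $|\varphi(\ell)-\int c\,d\mu|=O(\delta^2)$. The same lemma, applied to (C2), gives
\begin{equation}\label{eq:flag}
\mu(F_T=1)\leq\varphi([p_T])+\poly(|T|)\delta^2 .
\end{equation}

\emph{The flags.} Let $T\in\mcK$, and suppose $\varphi([p_T])>0$. Consider the following commuting operator strategy. The vector is $[p_T]\xi$, normalized. On question $q$, Alice measures the list $\mathbf a_{T,q}$ and Bob measures its mirror. By (T2), for some $\rho$ this strategy is rejected with probability at least $1/p(|T|)$.

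Now start from $\xi$, and measure $(p_T,\mathbf a_{T,q})$ together with $\bar{\mathbf a}_{T,q'}$ for this $\rho$. The outcome violates (C3) with probability at least $\varphi([p_T])/p(|T|)$. By Lemma~\ref{lem:measure}(b) and Theorem~\ref{thm:finite}(b), this probability is at most $\poly(|T|)\delta^2$. So $\varphi([p_T])\leq\poly(|T|)\delta^2$. Together with \eqref{eq:flag}, this proves (b) for a sufficiently large multiple $D$ of $D_0$. \qed

\section{Reducing the number of generators}\label{sec:transfer}

A trace on a subgroup need not extend to the whole group, so passing to subgroups does not reduce the number of generators in (TrPos). We substitute polynomials for the generators instead. The following is a rational variant of the notion of a $*$-wild algebra, due to Kruglyak and Samoilenko; see \cite{OS99}.

\begin{definition}
A $*$-algebra $\mcA_\Q$ is \emph{wild} if for every $n$ there are an integer $k$, self-adjoint elements $f_1,\dots,f_n\in\mcA_\Q$, and a $*$-homomorphism $\mcA_\Q\to M_k(\C\Z_2^{*n})$ sending each $f_i$ to the scalar matrix $x_i1_k$.
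\end{definition}

\begin{proposition}\label{prop:transfer}
If $K$ has a description by Bell functionals over some $\Q\Z_2^{*n}$, then it has a description over every wild algebra.
\end{proposition}

\begin{proof}
Let $\nu(t)=(3t-t^3)/2$ be the Newton--Schulz polynomial for the sign function, and let $\kappa(t)=(t^2-1)^2$. For $t\geq0$ we have $|\nu(t)-1|=(t-1)^2(t+2)/2\leq\kappa(t)$. So $|\nu-\sgn|\leq\kappa$ on $\R$, and
\begin{equation}\label{eq:newton}
|\nu(s)\nu(t)-\sgn(s)\sgn(t)|\leq(1+\kappa(s))(1+\kappa(t))-1 .
\end{equation}
For a Bell functional $\beta$, let $\beta'\in\mcA_\Q\otimes\mcA_\Q$ be the result of replacing each $x_i$ by $\nu(f_i)$. Put
\[
\Theta=\sum_{i,j=1}^n\big((1+\kappa(f_i))\otimes(1+\kappa(f_j))-1\big).
\]
Let $\varphi$ be a state on $\mcA\otimes\mcA$. In its GNS representation, the involutions $\sgn(f_i\otimes1)$ commute with the involutions $\sgn(1\otimes f_j)$. They define a state $\hat\varphi$ on $\C\Z_2^{*n}\otimes\C\Z_2^{*n}$. Each term of a Bell functional involves only two commuting operators, so \eqref{eq:newton} and functional calculus give
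\[
|\varphi(\beta')-\hat\varphi(\beta)|\leq\norm\beta_1\varphi(\Theta).
\]
Thus if $(\ell,D)$ describes $K$, then $\ell'$ and $D'+(\norm D_1+\sum_i\norm{\ell_i}_1)\Theta$ satisfy (D1).

For (D2), let $\tau$ be a tracial state on $\C\Z_2^{*n}$. Tensor it with the normalized trace on $M_k$, and pull the result back to a tracial state $\tau'$ on $\mcA$. Since $\nu(x_i)=x_i$ and $\kappa(x_i)=0$, we have $\varphi_{\tau'}(\beta')=\varphi_\tau(\beta)$ and $\varphi_{\tau'}(\Theta)=0$.
\end{proof}

\begin{proposition}\label{prop:wild}
Every algebra in \textup{(A1)--(A3)} is wild.
\end{proposition}

\begin{proof}
We may assume $n\geq2$. Let $m=n+1$ and $S=\diag(1,x_1,\dots,x_n)$. Let $W$ be the $m\times m$ matrix with entries $\delta_{jl}-2/m$. It is symmetric and orthogonal, and it has no zero entries. The matrix
\[
B_0=\frac15\begin{pmatrix}3S&4W\\4W&-3WSW\end{pmatrix}\in M_{2m}(\Q\Z_2^{*n})
\]
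is an involution. Write $e_{jl}$ for matrix units, and let $P_j\in M_2(\Q)$ be the orthogonal projection onto the vector $(1,j)$. In $M_{2m}(\C\Z_2^{*n})\otimes M_2$, put
\[
B=B_0\otimes e_{11},\qquad E=B^2=1\otimes e_{11},\qquad P=\sum_{j=1}^{2m}e_{jj}\otimes P_j .
\]

We claim that for every nonzero algebraic number $\zeta$, the $*$-algebra $\mathcal B$ over $\Q$ generated by $P$, $E$ and $\zeta B$ contains the scalar matrices $x_i1_{4m}$. The matrix $EPE=\sum_j(1+j^2)^{-1}e_{jj}\otimes e_{11}$ has distinct nonzero rational coefficients, so $\mathcal B$ contains each $e_{jj}\otimes e_{11}$. Multiplying on the left by $(1-E)P$ gives a nonzero multiple of $e_{jj}\otimes e_{21}$. Hence $\mathcal B$ contains $e_{jj}\otimes M_2(\Q)$.

Call $j$ \emph{good} if $\mathcal B$ contains $\Q(\zeta)\,e_{jj}\otimes e_{11}$. The first entry of $\zeta B$ is $3\zeta/5$ and $\zeta$ is algebraic, so $1$ is good. Suppose $j$ is good and $(B_0)_{jl}$ is a nonzero rational. Multiplying the corresponding entry of $\zeta B$ by $\zeta^{-1}e_{jj}\otimes e_{11}$ shows that $e_{jl}\otimes e_{11}\in\mathcal B$, and then $l$ is good. The entries of $W$ connect all the indices. So $\mathcal B$ contains all matrix units and the scalar $\zeta^{-1}$. It therefore contains $B$ and the entries of $S$, which proves the claim.

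Each algebra in (A1)--(A3) surjects onto one of the following four. In each case we give a homomorphism whose image contains $P$, $E$, and some $\zeta B$.
\begin{itemize}
\item For $\Q^*\ang x$, send $x\mapsto P+\sqrt{-1}\,B$.
\item For $\Q\ang{x_1,x_2}$, send the generators to $P$ and $B$.
\item For $\Q\Z_2^{*3}$, send the generators to $2P-1$, $1-E+B$, and $1-E-B$.
\item For $\Q[\Z_p*\Z_q]$ with $p\geq2$ and $q\geq3$, let $\zeta_p,\zeta_q$ be primitive roots of unity, and send the generators to
\[
a=P+\zeta_p(1-P),\qquad b=1-E+\zeta_q\frac{E+B}2+\zeta_q^{-1}\frac{E-B}2 .
\]
The powers of $a$ average to $P$, the powers of $b$ average to $1-E$, and $b-b^{-1}=(\zeta_q-\zeta_q^{-1})B$.
\end{itemize}
We take $f_i$ to be the self-adjoint part of a preimage of $x_i1_{4m}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:pos}, \ref{thm:trpos} and \ref{thm:games}}

All the upper bounds follow from Lemma~\ref{lem:upper}. For the lower bounds we use a single convex set in $\R^3$. Let $\mcL$ be the set of pairs $(e,n)$ such that the $e$th Turing machine halts on input $n$. Let $N$ be as in Lemma~\ref{lem:padding}, and put
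\[
r_e=\sum_{n\,:\,(e,n)\notin\mcL}2^{-N(e,n)}.
\]
Then $r_e=0$ if and only if the $e$th machine halts on every input, so $\{e:r_e=0\}$ is $\Pi^0_2$-complete. If the machine has an undecidable halting set, then $r_e$ is not computable, since that set can be read off from the binary expansion of $r_e$.

\begin{proposition}\label{prop:hard}
There is a compact convex set $K\subset\R^3$, with a description by Bell functionals, such that $h_K(2^{1-e},-1,1)=4^{-e}+r_e$ for all $e\in\N$.
\end{proposition}

\begin{proof}
Let $S_0$ consist of the zero array and, for every $e\in\N$, the arrays with three rows such that
\begin{itemize}
\item $b_{1j}=1$ exactly for $j=e$, and $b_{2j}=1$ exactly for $j=2e$;
\item $b_{3j}=0$ unless $j=N(e,n)$ for some $n$.
\end{itemize}
Let $S\subseteq S_0$ consist of the arrays with $b_{3j}=0$ whenever $j\in N(\mcL)$. The set $S$ is closed in the product topology, so the convex hull $K$ of $c(S)$ is compact.

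On $c(S)$ we have $c_2=c_1^2$, and hence
\[
2^{1-e}c_1-c_2+c_3-4^{-e}=c_3-(c_1-2^{-e})^2 .
\]
Among the points with $c_1=2^{-e}$, the maximum of the right side is $r_e$. If $c_1=2^{-e'}$ with $e'\neq e$, then $c_3\leq2^{-2e'-2}\leq(c_1-2^{-e})^2$. At the origin the right side is negative. This gives the formula for $h_K$.

Apply Theorem~\ref{thm:digits} to the set $\mcK$ from Lemma~\ref{lem:padding}(b), with the following circuits. Let $F_{1^j}(b)=b_{3j}$. Let $F_{0^j}(b)=1$ exactly when the first $j$ columns of $b$ do not extend to an array in $S_0$. Let $F_T=0$ for all other $T$. This is a polynomial-time family by Lemma~\ref{lem:padding}(a). Arrays in $S$ satisfy the hypothesis of Theorem~\ref{thm:digits}(a). Taking convex combinations of traces gives (D2).

Let $\varphi$ be a state, and let $\mu$ be as in Theorem~\ref{thm:digits}(b). Suppose that $F_{0^j}(b)=0$, and that $b_{3j'}=0$ for all $j'\leq j$ in $N(\mcL)$. Then the first $j$ columns of $b$ extend to an array in $S$, so $\dist(c(b),K)\leq\sqrt3\,2^{-j}$. A union bound gives
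\[
\mu\big(\dist(c,K)>\sqrt3\,2^{-j}\big)\leq\poly(j)\varphi(D).
\]
Since $K$ is convex and $\dist(c,K)\leq\sqrt3$,
\begin{align*}
\dist(\varphi(\ell),K)&\leq\varphi(D)+\int\dist(c,K)\,d\mu\\
&\leq\Big(1+\sum_{j\geq1}\sqrt3\,2^{1-j}\poly(j)\Big)\varphi(D).
\end{align*}
The series converges, so (D1) holds after we multiply $D$ by a large integer.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:pos} and \ref{thm:trpos}]
By Propositions~\ref{prop:transfer}, \ref{prop:wild} and \ref{prop:hard}, the set $K$ has a description $(\ell,D)$ over $\mcA_\Q$. Fix one, and put
\begin{equation}\label{eq:alpha}
\alpha_e=4^{-e}-2^{1-e}\ell_1+\ell_2-\ell_3+3D .
\end{equation}
The map $e\mapsto\alpha_e$ is computable, because $\ell$ and $D$ do not depend on $e$. By \eqref{eq:support},
\[
\min_\varphi\varphi(\alpha_e)=\min_\tau\tau(\mathsf m(\alpha_e))=-r_e .
\]
So $\alpha_e$ is positive if and only if $r_e=0$, and $\mathsf m(\alpha_e)$ is trace-positive if and only if $r_e=0$.
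\end{proof}

In particular, both problems are already $\Pi^0_2$-hard on a fixed finite-dimensional space of polynomials. To pass to games we use a standard construction. Apart from trivial questions, its outputs are tilted XOR games in the sense of \cite{CCT26}.

\begin{lemma}\label{lem:game}
Let $\beta$ be a Bell functional over $\Q\Z_2^{*n}$, and let $s$ be a rational number with $0\leq s\leq1-\norm\beta_1$. We can compute a game with $n+2$ questions and two answers per player whose commuting operator value is $s+\frac12\norm\beta_1+\frac12\max_\varphi\varphi(\beta)$.
\end{lemma}

\begin{proof}
The questions are $0,\dots,n$ and $\bot$. The answers are $\pm1$, and any answer to question $0$ is read as $+1$. The pair $(i,j)$ is asked with probability $|\beta_{ij}|$, and the players win if the product of their answers is $\sgn\beta_{ij}$. The pair $(\bot,\bot)$ is asked with probability $s$ and always wins. The pair $(\bot,0)$ is asked with the remaining probability and always loses. Projective strategies on the questions $1,\dots,n$ correspond to states on $\C\Z_2^{*n}\otimes\C\Z_2^{*n}$, which gives the formula.
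\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:games}]
Define $\alpha_e$ by \eqref{eq:alpha}, using the Bell functionals from Proposition~\ref{prop:hard}. Choose an integer $C\geq\sup_e\norm{\alpha_e}_1$. Apply Lemma~\ref{lem:game} with $\beta=-\alpha_e/C$ and $s=(1-\norm\beta_1)/2$. The resulting game has value $\frac12+\frac{r_e}{2C}$, which proves the statements about games. For the last statement, take $\alpha_e\in\Q[G\times G]$ with $r_e$ noncomputable. For a large integer $C$, the element $C-\alpha_e$ is positive and has norm $C+r_e$.
\end{proof}

\section{Proof of Theorem~\ref{thm:universal}}

We assume (O) throughout this section.

\begin{proposition}\label{prop:allK}
Every nonempty effectively closed compact convex set $K\subset\R^d$ has a description by Bell functionals.
\end{proposition}

\begin{proof}
After a rational dilation and translation, we may assume that $K\subseteq[0,1]^d$. For rational $\theta$ and $t$, the condition $h_K(\theta)<t$ is RE. Indeed, by compactness it holds if and only if it holds for the intersection of the cube with finitely many of the defining half-spaces, and this can be checked by linear programming.

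Consider triples $T=(j,\theta,t)$ with $j\in\N$, $\theta\in2^{-j}\Z^d\cap[-1,1]^d$, and $t\in2^{-j}\Z\cap[-5d,5d]$. Encode them by strings of length between $j$ and $O(j)$. Let $c^{(j)}(b)$ be $c(b)$ truncated after $j$ digits. Put
\[
F_T(b)=1\iff\theta\cdot c^{(j)}(b)\geq t,\qquad\mcK=\{T:h_K(\theta)+d2^{-j}<t\},
\]
and let $F_T=0$ for strings that encode no triple. The set $\mcK$ is RE, so it has a test by (O), and Theorem~\ref{thm:digits} applies. If $c(b)\in K$, then $\theta\cdot c^{(j)}(b)\leq h_K(\theta)+d2^{-j}$, so $F_T(b)=0$ for all $T\in\mcK$. This gives (D2).

Let $\varphi$ be a state with associated measure $\mu$. Fix a unit vector $u\in\R^d$, and let $h=h_K(u)$. For each $j$, choose $\theta$ as above with $\norm{\theta-u}_\infty\leq2^{-j}$. Let $t$ be the least element of $2^{-j}\Z$ that exceeds $h+2d2^{-j}$. Since $h_K(\theta)\leq h+d2^{-j}$, the triple $T=(j,\theta,t)$ is in $\mcK$. If $u\cdot c(b)\geq h+5d2^{-j}$, then
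\[
\theta\cdot c^{(j)}(b)\geq u\cdot c(b)-2d2^{-j}\geq t .
\]
Hence $\mu(u\cdot c-h\geq5d2^{-j})\leq\poly(j)\varphi(D)$. We always have $u\cdot c-h\leq d$, so
\[
u\cdot\int c\,d\mu-h\leq\sum_{j\geq1}10d\,2^{-j}\poly(j)\,\varphi(D)=O(\varphi(D)),
\]
uniformly in $u$. The supremum over $u$ of the positive part of the left side is $\dist(\int c\,d\mu,K)$. So (D1) holds after we multiply $D$ by a large integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
(a) Suppose (ii) or (iii) holds. Lemma~\ref{lem:upper} with $R=1$ enumerates the rational pairs $(\theta,t)$ with $h_K(\theta)<t$. The corresponding closed half-spaces intersect in $K$, which proves (i).

Conversely, let $K$ be effectively closed. After a rational translation, $K$ contains the ball of radius $1/R$ about the origin for some $R\in\N$. By Propositions~\ref{prop:transfer}, \ref{prop:wild} and \ref{prop:allK}, it has a description $(\ell,D)$ over $\Q G$. In $C^*(G\times G)$ we have $0\leq D\leq W$ for some $W\in\N$. For every unit vector $u$, condition (D1) and the bound $h_K(u)\geq1/R$ give
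\[
u\cdot\ell\leq h_K(u)+D\leq h_K(u)(1+RD).
\]
Put $Q=(1-D/W)^{RW}$ and $\alpha_i=Q\ell_iQ$. For $0\leq t\leq W$ we have
\[
(1-t/W)^{2RW}(1+Rt)\leq\exp(-2Rt)(1+Rt)\leq1 .
\]
Hence $u\cdot\alpha\leq h_K(u)$, and so $\varphi(\alpha)\in K$ for every state $\varphi$. If $\varphi(D)=0$, then $Q$ fixes the GNS vector of $\varphi$, so $\varphi(\alpha)=\varphi(\ell)$. By (D2), every point of $K$ has the form $\varphi_\tau(\alpha)$. Thus the elements $\alpha_i$ give (ii), and the elements $\mathsf m(\alpha_i)$ give (iii).

(b) Lemma~\ref{lem:upper}, applied to $\alpha^*\alpha$, shows that every norm is right-c.e. If $r>0$ is right-c.e., then $[-r,r]$ is effectively closed, and (a) gives a self-adjoint element of norm $r$.

(c) Values of games are right-c.e.\ by Lemma~\ref{lem:upper}, and the values $0$ and $1$ are clearly attained. For the other values we have to make up for the loss of scale in Lemma~\ref{lem:game}. Let $(t_e)_{e\in\N}$ be a uniformly right-c.e.\ sequence in $[0,1]$ in which every right-c.e.\ real in $[0,1]$ occurs infinitely often. For $0\leq j<8^e$, let $j_1,j_2,j_3$ be the digits of $j$ in base $2^e$, and put
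\[
t_{ej}=\min\big(1,\max(0,8^et_e-j)\big),\qquad u_{ej}=\big(1/e,\,2^{-e}j_1,\,2^{-e}j_2,\,2^{-e}j_3\big).
\]
The point $u_{ej}$ has distance at least $2^{-e-1}$ from every other point of the family. Define
\[
K=\big\{(u,z)\in[0,1]^4\times[-4,1]:\ 2u_{ej}\cdot u+z\leq|u_{ej}|^2+4^{-e-1}t_{ej}\text{ for all }e,j\big\}.
\]
This set is effectively closed. By the separation of the points, it contains $(u_{ej},\,4^{-e-1}t_{ej}-|u_{ej}|^2)$ for all $e,j$. So each of the displayed inequalities is attained with equality somewhere on $K$.

Let $(\ell,D)$ describe $K$ by Bell functionals in $n$ variables, and put $n_1=n+2$. By \eqref{eq:support}, the Bell functionals
\[
\beta_{ej}=(2u_{ej},1)\cdot\ell-9D-|u_{ej}|^2
\]
satisfy $\max_\varphi\varphi(\beta_{ej})=4^{-e-1}t_{ej}$. Their norms $\norm{\beta_{ej}}_1$ are uniformly bounded.

Given a right-c.e.\ real $r\in(0,1)$, choose a large $e$ with $t_e=r$. Let $j=\lfloor8^er\rfloor$ and $\beta=2^{3-e}\beta_{ej}$. Then
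\[
\tfrac12\max_\varphi\varphi(\beta)=8^{-e}t_{ej}=r-8^{-e}j .
\]
As $e$ grows, $\norm\beta_1$ tends to $0$ and $s=8^{-e}j-\frac12\norm\beta_1$ tends to $r$. So for large $e$, Lemma~\ref{lem:game} applies and gives a game with value $r$.
\end{proof}

\end{document}
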